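# Non-uniqueness for the nonlinear Schrödinger equation and the Gross–Pitaevskii hierarchy at every supercritical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing or focusing nonlinear Schrödinger equation on $\mathbb R^d$, $d\ge2$, with an odd power nonlinearity. For every $s\ge0$ below the scaling exponent, we construct arbitrarily small data in $H^s$ that have a continuum of global, scattering, strong $H^s$ solutions. In the energy-supercritical case the solutions can be taken to conserve mass and energy. Thus finite-energy solutions of the defocusing energy-supercritical equation are not unique. The scaling exponent is also the exact threshold for uniqueness for the Gross–Pitaevskii hierarchy on $\mathbb R^d$, $d\ge3$.

## 1. Introduction

We study
$$i\partial_tu+\tfrac12\Delta u=F(u):=\kappa|u|^{p-1}u,\qquad x\in\mathbb R^d, \tag{1.1}$$
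where $\kappa=1$ (defocusing) or $\kappa=-1$ (focusing). A dilation removes the factor $\frac12$. Throughout,
$$d\ge2,\qquad p\ge3\text{ is an odd integer},\qquad \nu=\frac1{p-1},\qquad s_c=\frac d2-2\nu>0 .$$
The last condition excludes only $(d,p)=(2,3)$.

### 1.1. Previous results

The derivation of the cubic equation from many-body quantum dynamics by the hierarchy method rests on a uniqueness theorem for the Gross–Pitaevskii (GP) hierarchy [ESY, KM]. Herr and Sohinger [HS] proved such theorems on rectangular tori and showed that their space-time estimate is sharp. This leaves the question of where uniqueness itself fails. Solutions of the cubic equation give factorized solutions of the hierarchy, so the question is tied to Kato's problem of unconditional uniqueness [K].

The positive results now reach the scaling exponent.

- Hong, Taliaferro and Xie [HTX] proved uniqueness for the cubic hierarchy on $\mathbb R^d$, $d\ge3$, at regularity $s>s_c$.
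- Chen, Shen and Zhang [CSZ] proved uniqueness in $C_t\dot H^{s_c}$ for the cubic and quintic equations with $s_c>1$.
- Luo and Zheng [LZ] proved uniqueness in $C_t\dot H^{1/2}(\mathbb R^3)$ for the cubic equation. For $\mathbb T^3$, see [T3].
- Chen, Holmer and Shen [CHS] proved uniqueness of weak $L^\infty_tH^1$ solutions of the defocusing energy-critical equation in dimensions three and four.

For $0<s<s_c$, norm inflation is known [CCT]. It compares solutions with different data and does not give non-uniqueness. Christ [C] and Peng [P] proved non-uniqueness on $\mathbb T$ for generalized solutions, which are so rough that the nonlinearity has to be redefined. For the focusing mass-critical equation, weak continuations past blow-up are not unique, but they are not strongly continuous in $L^2$; see [T].

For $\kappa=1$ and $s_c>1$, global finite-energy weak solutions have long been known to exist [GV]. Struwe [S] proved that a weak solution satisfying the energy inequality agrees with a sufficiently regular solution if one exists. To my knowledge, uniqueness for general finite-energy data has remained open, and no non-uniqueness of distributional solutions of the defocusing equation (1.1) was known in any class.

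### 1.2. New results

A *strong $H^s$ solution* on $[0,T]$ or $[0,\infty)$ is a function $u\in C_tH^s$ such that the pointwise product $F(u)$ lies in $L^1_tH^s$ and
$$u(t)=e^{it\Delta/2}u(0)-i\int_0^te^{i(t-t')\Delta/2}F(u(t'))\,dt'.$$
Such a function is a distributional solution. On $[0,\infty)$ it scatters: $e^{-it\Delta/2}u(t)$ converges in $H^s$ as $t\to\infty$.

A family $(u^c)_{c\in[0,1]}$ *branches from $u_0$* if $u^c(0)=u_0$ for all $c$ and, whenever $c\ne c'$, we have $|u^c(t)|\ne|u^{c'}(t)|$ along a sequence $t\to0$.

**Theorem A.** *Let $\kappa=\pm1$, $0\le s<s_c$ and $\varepsilon>0$. There are a compactly supported $u_0\in H^s(\mathbb R^d)$, smooth away from the origin, and a family $(u^c)_{c\in[0,1]}$ of strong $H^s$ solutions of (1.1) on $[0,\infty)$ that branches from $u_0$. These solutions conserve mass and satisfy*
$$\sup_{t\ge0}\|u^c(t)\|_{H^s}<\varepsilon,\qquad \|u^c(t)\|_{L^\infty}\le C\big(1+t^{-1/(p-1)}\big).$$

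Together with [LZ], this shows that the cubic equation on $\mathbb R^3$ has unconditional uniqueness in $H^s$ if and only if $s\ge\frac12$. The exponent in [CSZ] is likewise optimal.

**Theorem B.** *Let $s_c>1$ and $\frac d2-\frac d{p+1}\le s<s_c$, which is a nonempty range. Then the solutions of Theorem A belong to $C([0,\infty);H^1\cap L^{p+1})$ and conserve the energy*
$$E(u)=\int\tfrac12|\nabla u|^2+\tfrac{2\kappa}{p+1}|u|^{p+1}\,dx .$$

So uniqueness fails for the defocusing energy-supercritical equation, even among global solutions that conserve mass and energy. Examples are $(d,p)=(3,7),(4,5),(5,3)$.

**Theorem C.** *Let $0\le s<s_c$ and $s\le\frac{d-1}2$. The data from which a family of local strong $H^s$ solutions branches are dense in $H^s$. If $s_c>1$, the data from which a family of local solutions conserving mass and energy branches are dense in $H^1\cap L^{p+1}$.*

For the hierarchy we use the notation of [HS]. Thus $B_{j,k+1}$ is the collision operator and $S^{(k,\alpha)}=\prod_{j\le k}\langle\nabla_{x_j}\rangle^\alpha\langle\nabla_{x_j'}\rangle^\alpha$.

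**Corollary D.** *Let $d\ge3$, $b_0\in\mathbb R\setminus\{0\}$ and $0\le\alpha<\frac d2-1$. On $\mathbb R^d$, the hierarchy*
$$i\partial_t\gamma^{(k)}+(\Delta_{\vec x_k}-\Delta_{\vec x_k'})\gamma^{(k)}=b_0\sum_{j=1}^kB_{j,k+1}\gamma^{(k+1)}$$
*has a continuum of distinct factorized mild solutions on $[0,\infty)$ with the same initial data. They have trace one and satisfy*
$$\sup_{t\ge0}\operatorname{Tr}|S^{(k,\alpha)}\gamma^{(k)}(t)|\le C^k,\qquad\int_0^\infty\|S^{(k,\alpha)}B_{j,k+1}\gamma^{(k+1)}(t)\|_{L^2}\,dt\le C^k .$$

Hence the threshold in [HTX] is sharp, and imposing the Klainerman–Machedon space-time bound does not lower it. For $d\ge5$, uniqueness fails at the energy level $\alpha=1$.

The construction uses dispersion on $\mathbb R^d$ and does not cover tori. The data are singular at one point, so we do not decide whether non-uniqueness can develop from smooth data.

### 1.3. The mechanism

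The datum is a sum of pairs of wave packets, called *pumps*, at scales tending to zero. The two pumps of the $j$-th pair cross at a time $t_j\to0$. Suppose that a third packet, the *signal*, passes through this crossing. A four-wave resonance then creates a new signal, which is slower and stronger. We aim it at the crossing of pair $j-1$.

An infinite chain of such amplifiers turns a signal that vanishes at $t=0$ into a nonzero signal at every $t>0$. Its strength $c$ is a free parameter. Two features make this rigorous.

1. The packets are products of one-dimensional diverging beams. This gives exact resonances, and it excludes all unwanted encounters.
2. The map from incoming to outgoing signal is quasi-compact. For suitable pump phases it is also positive along an invariant line. It therefore has a smooth dominant mode with large gain.

The principle that instability at infinitely many scales causes non-uniqueness comes from fluid mechanics [JS, V, ABC]. For the complex Ginzburg–Landau equation, see [CGL]. We also use multiphase geometric optics [JMR, CDS], resonant rectangles as in [CKSTT], and an inequality of Lasota–Yorke type [LY]. Beyond standard functional and harmonic analysis, the only result needed in the proof is the Strichartz estimate [KT].

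## 2. Beams and tubes

Let $L\ge16$ be a power of two and let $0<\delta\le\frac1{10}$. Put
$$\Lambda=2L^2,\qquad\omega=\Lambda^\nu L^{-d/2}=2^\nu L^{-s_c},\qquad Q=[-\delta,\delta]^d,\qquad S_j(t,x)=(\Lambda^jt,(-L)^jx).$$
We use $S_j$ in both one and $d$ space dimensions. For $t\ge0$, $\xi\in\mathbb R$ and integers $m\ge0$, define
$$Y_0=\frac{\xi-t+2}{t+1},\quad\varphi_0=\frac{(\xi+3)^2}{2(t+1)},\quad Y_m=Y_0\circ S_m,\quad\varphi_m=2^m\varphi_0\circ S_m,\quad\rho_m(t)=\frac{\Lambda^mt+1}{L^m}.$$
Then
$$\partial_t\varphi_m+\tfrac12(\partial_\xi\varphi_m)^2=0,\qquad\partial_\xi\varphi_m=(-2L)^m(1+Y_m),\qquad\partial_\xi^2\varphi_m=\rho_m'/\rho_m. \tag{2.1}$$
The level set $Y_m=y$ is the *ray*
$$\xi=(-1)^m\big[(1+y)(2L)^mt-(2-y)L^{-m}\big], \tag{2.2}$$
whose velocity is $\partial_\xi\varphi_m$. The $m$-th *beam* is $B_m=\{(t,\xi):t\ge0,\ |Y_m|\le\delta\}$.

**Lemma 2.1.** *Let $m<n$. If $n-m$ is even, then $B_m\cap B_n=\emptyset$. If $n-m$ is odd, the ray $y$ of $B_m$ meets the ray $y'$ of $B_n$ exactly once, at the time $t$ given by*
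$$2^nL^{m+n}\,t=\frac{(2-y)+(2-y')L^{m-n}}{(1+y')+(1+y)(2L)^{m-n}}\in\Big(\frac85,\frac52\Big). \tag{2.3}$$

*Proof.* Equate the two expressions (2.2). In the even case the resulting time is negative. In the odd case we get (2.3). The fraction lies between $1.9/(1.1\cdot\frac{33}{32})$ and $2.1\cdot\frac{17}{16}/0.9$. ∎

In particular, $B_0$ and $B_1$ meet only at times in the interior of
$$I=[t_-,t_+]=\Big[\frac4{5L},\frac5{4L}\Big]\subset(\Lambda^{-1},1).$$
Define the *tubes*
$$\mathcal T_{mn}=\{(t,x):(t,x_1)\in B_m,\ (t,x_i)\in B_n\text{ for }2\le i\le d\}.$$
Collision $j$ involves the pump tubes $\mathcal T_{j,j+1}$ and $\mathcal T_{j+1,j}$, the incoming signal tube $\mathcal T_{j+1,j+1}$, and the outgoing signal tube $\mathcal T_{jj}$.

Given $J\ge0$, let, for $j\ge J$,
$$\mathcal D_j=S_j^{-1}\Big(\mathcal T_{01}\cup\mathcal T_{10}\cup\big(\mathcal T_{11}\cap\{t\ge\Lambda^{-1}\}\big)\cup\big(\mathcal T_{00}\cap\{t_-\le t<1\}\big)\Big).$$
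For $j=J$, we omit the restriction $t<1$.

**Lemma 2.2.** *The sets $\mathcal D_j$, $j\ge J$, are pairwise disjoint.*

*Proof.* These sets are made of the pump tubes and the truncated signal tubes $\mathcal T_{jj}\cap\{t\ge\Lambda^{-j}t_-\}$. Each pump tube is allotted to one $\mathcal D_j$. For $j>J$, the $j$-th signal tube is cut at $t=\Lambda^{-j}$ into two disjoint parts, allotted to $\mathcal D_j$ and $\mathcal D_{j-1}$.

Suppose that two of these tubes, with indices $(m,n)\neq(m',n')$, share a point at time $t$. It suffices to show that all four indices lie in some $\{j,j+1\}$. Indeed, then $t\in\Lambda^{-j}I$, and the point is allotted to $\mathcal D_j$ in both tubes. Recall that $|m-n|\le1$ and $|m'-n'|\le1$.

If $m=m'$, then $n-n'$ is odd and $|n-n'|\le2$. Thus $\{n,n'\}=\{j,j+1\}$ for some $j$. Since $m$ is within distance one of both, $m\in\{j,j+1\}$. The case $n=n'$ is the same.

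Now let $m\ne m'$ and $n\ne n'$. By (2.3), the ratio of
$$2^{\max(m,m')}L^{m+m'}\quad\text{and}\quad2^{\max(n,n')}L^{n+n'}$$
lies in $(\frac12,2)$. Both are powers of two, so they are equal. The maxima differ by at most one and $L\ge16$. Hence the sums agree and the maxima agree, so $\{m,m'\}=\{n,n'\}$.

If $(m,m')=(n',n)$, then $|m-m'|=1$ and we are done. Otherwise both tubes are signal tubes, say with $m<m'$. If $m'\ge m+3$, then (2.3) gives $t<\Lambda^{-m}t_-$, which the truncation excludes. So $m'=m+1$. ∎

## 3. One collision

The substitution $u=\Lambda^{j\nu}v\circ S_j$ turns (1.1) into
$$i\partial_tv+\tfrac h2\Delta v=F(v),\qquad h=h_j:=2^{-j}. \tag{3.1}$$
It maps the tubes of collision $j$ to those of collision $0$.

### 3.1. Phases

For $\mu=(m,n)\in\mathbb Z^2$, let
$$\Psi_\mu(t,x)=[(1-m)\varphi_0+m\varphi_1](t,x_1)+\sum_{i=2}^d[(1-n)\varphi_0+n\varphi_1](t,x_i).$$
With $W=\partial_\xi(\varphi_1-\varphi_0)$, equation (2.1) gives
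$$\Omega_\mu:=\partial_t\Psi_\mu+\tfrac12|\nabla\Psi_\mu|^2=\frac{m(m-1)}2W(t,x_1)^2+\frac{n(n-1)}2\sum_{i=2}^dW(t,x_i)^2 .$$
Thus $\Omega_\mu=0$ for $\mu$ in the *resonant set* $\mathcal R=\{0,1\}^2$.

Define $K_\mu$ like $\mathcal T_{mn}$, but use $B_0\cap B_1$ in place of the beam whenever the index is not $0$ or $1$. If $\mu\in\mathcal R$, then $K_\mu=\mathcal T_\mu$, and these four tubes are disjoint at times $t\notin I$. If $\mu\notin\mathcal R$, then $K_\mu$ is a compact subset of $(\mathcal T_{01}\cup\mathcal T_{10})\cap\{t\in I\}$. Moreover,
$$\Omega_\mu>0\quad\text{on }K_\mu\qquad(\mu\notin\mathcal R), \tag{3.2}$$
because $W=-2L(1+Y_1)-(1+Y_0)\neq0$ on $B_0\cap B_1$.

### 3.2. Amplitudes

An *amplitude* is a family $a=(a_\mu)_{\mu\in\mathbb Z^2}$ of smooth functions on $[0,\infty)\times\mathbb R^d$, with finitely many nonzero members, such that
$$\operatorname{supp}a_\mu\subset K_\mu,\qquad a_{00}=0\ \text{ for }t\le t_- .$$
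Let $\Pi$ keep the components $\mu\in\mathcal R$, and let $\Pi^\perp=1-\Pi$. We call $a$ *resonant* if $a=\Pi a$.

For $\mu=(m,n)\in\mathcal R$, the *$\mu$-label* of $(t,x)$ is
$$y=(Y_m(t,x_1),Y_n(t,x_2),\dots,Y_n(t,x_d)).$$
A *$\mu$-ray* is a line on which this label is constant. The *profile* $\tilde a_\mu$ is defined by
$$a_\mu(t,x)=(\rho_m\rho_n^{d-1})^{-1/2}\,\tilde a_\mu(t,y).$$
It is supported in $y\in Q$ and has the same $L^2$ norm as $a_\mu(t)$.

Let $\mathcal A$ be the space of amplitudes for which all the seminorms
$$\sum_\mu\|a_\mu\|_{C^k([0,1]\times\mathbb R^d)}+\sum_{\mu\in\mathcal R}\sup_{t\ge0}\|\tilde a_\mu(t)\|_{C^k_y},\qquad k\ge0,$$
are finite. Define $\mathcal A'$ in the same way, with the weight $(1+t)^2$ inside the supremum. Continuity statements below refer to a fixed finite set of indices $\mu$.

Put $X_\mu=\partial_t+\nabla\Psi_\mu\cdot\nabla+\frac12\Delta\Psi_\mu$ and
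$$\mathcal N(a)_\mu=\kappa\sum_{\mu_1-\mu_2+\dots+\mu_p=\mu}a_{\mu_1}\overline{a_{\mu_2}}\cdots a_{\mu_p}.$$
Since $\Psi_\mu$ is affine in $\mu$, the function $v=\sum_\mu a_\mu e^{i\Psi_\mu/h}$ satisfies
$$i\partial_tv+\tfrac h2\Delta v-F(v)=\sum_\mu\mathcal E_h(a)_\mu e^{i\Psi_\mu/h},$$
where
$$\mathcal E_h(a)=-h^{-1}\Omega a+iXa+\tfrac h2\Delta a-\mathcal N(a). \tag{3.3}$$
Here $\Omega$, $X$ and $\Delta$ act componentwise. We record three facts.

**(a)** For $\mu\in\mathcal R$, the operator $X_\mu$ acts on profiles as $\partial_t$, by (2.1). The Laplacian acts as $\rho_m^{-2}\partial_{y_1}^2+\rho_n^{-2}\sum_{i\ge2}\partial_{y_i}^2$. Hence $\Delta:\mathcal A\to\mathcal A'$ is continuous.

**(b)** The operators $X$ and $\Omega^{-1}$ are continuous on $\Pi^\perp\mathcal A=\Pi^\perp\mathcal A'$, by compactness of the supports and (3.2).

**(c)** The real-multilinear map defining $\mathcal N$ is continuous from $\mathcal A^p$ to $\mathcal A'$. For $t\notin I$ it acts componentwise, so that $\mathcal N(a)_\mu=F(a_\mu)$.

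To check the supports in (c), consider the first indices of $\mu_1,\dots,\mu_p$. If they all equal $0$, or all equal $1$, then so does $m$, and the product is supported in $(t,x_1)\in B_m$. Otherwise it is supported in $(t,x_1)\in B_0\cap B_1$. The second index is treated in the same way. The componentwise action follows from disjointness of the tubes. For large $t$, the profile of a product has the factor $(\rho_m\rho_n^{d-1})^{-(p-1)/2}$. This is $O(t^{-2})$, since $s_c>0$ means $d(p-1)/2>2$.

### 3.3. The pumps

If $a$ has only the components $01$ and $10$, then so does $\Pi\mathcal N(a)$. They are
$$q_0(|a_{01}|^2,|a_{10}|^2)\,a_{01}\quad\text{and}\quad q_0(|a_{10}|^2,|a_{01}|^2)\,a_{10},$$
where $q_0$ is a real polynomial.

Fix a smooth $\chi\ge0$ supported in $Q$, with $\chi=1$ on $\frac12Q$. Let $A>0$, and let $\vartheta$ be a smooth real function near $Q$. Both will be chosen in Section 4. Define $a^*\in\mathcal A$, with only these two components, by
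$$\tilde a^*_{01}=A\chi(y)e^{i\vartheta(y)-i\Theta_{01}},\qquad\tilde a^*_{10}=A\chi(y)e^{-i\Theta_{10}}.$$
Here $\Theta_\mu$ is the integral of the corresponding factor $q_0$ along the $\mu$-ray, from time $0$ to time $t$. It depends only on the moduli, which are prescribed, so it is independent of $\vartheta$. By construction,
$$iXa^*=\Pi\mathcal N(a^*).$$

Let $\mathcal N'(a^*)$ be the real-linear derivative. On resonant amplitudes set
$$\mathcal Lb=iXb-\Pi\mathcal N'(a^*)b .$$
A term of $\mathcal N'(a^*)b$ containing $b_{mn}$ has index sum $m+n$. A term containing $\overline{b_{mn}}$ has index sum $2-m-n$. So $\mathcal L$ acts separately on the *pump components* $(b_{01},b_{10})$ and the *signal components* $(b_{00},b_{11})$. For the latter, $\mathcal Lb=0$ reads
$$iX_{11}b_{11}=Vb_{11}+g\,\overline{b_{00}},\qquad iX_{00}b_{00}=Vb_{00}+g\,\overline{b_{11}}. \tag{3.4}$$
Here $V$ is a real homogeneous polynomial of degree $\frac{p-1}2$ in $|a_{01}^*|^2,|a_{10}^*|^2$, and
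$$g=\kappa\,q_1(|a^*_{01}|^2,|a^*_{10}|^2)\,a^*_{01}a^*_{10}.$$
The polynomial $q_1$ is homogeneous of degree $\frac{p-3}2$ and has positive coefficients. For $p=3$ we have $q_1=2$.

Let $C_Q^\infty$ denote the smooth functions on $\mathbb R^d$ supported in $Q$. The incoming and outgoing signals of an amplitude $b$ are
$$\operatorname{In}b=\tilde b_{11}(\Lambda^{-1},\cdot)\in C_Q^\infty,\qquad\operatorname{Out}b=\omega\,\tilde b_{00}(1,\cdot)\in C_Q^\infty .$$

**Lemma 3.1.** *For resonant $f\in\mathcal A'$ and $z\in C^\infty_Q$, there is a unique resonant $b=\mathcal S(f,z)\in\mathcal A$ such that $\mathcal Lb=f$, $\operatorname{In}b=z$, and the pump components of $b$ vanish at $t=0$. The map $\mathcal S$ is real-linear and continuous.*

*Proof.* For the four profiles the equation is $\partial_t\tilde b=\mathcal K(t)\tilde b-i\tilde f$. The operator $\mathcal K(t)$ consists of multiplications by smooth functions, conjugations, and affine changes of $y$. By (c) it preserves support in $Q$, and it is diagonal for $t\notin I$. On $C^k$ functions supported in $Q$, it is strongly continuous in $t$ and has norm $O_k((1+t)^{-2})$.

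Solve the decoupled equation for $\tilde b_{11}$ from $t=\Lambda^{-1}$ back to $t=0$. Then solve the whole system forward, with the other three components initially zero. Gronwall's inequality bounds all $y$-derivatives uniformly in time. The equation bounds the time derivatives on $[0,1]$. Finally, $b_{00}=0$ for $t\le t_-$, because $f_{00}=0$ there. ∎

## 4. The gain operator

Define the *gain operator* by $Gz=\operatorname{Out}\mathcal S(0,z)$.

**Proposition 4.1.** *We can choose $A$ and $\vartheta$ so that the following hold for some $r\ge2$.*

1. *For all large $k$, all $l\ge0$ and all $z\in C_Q^\infty$, we have $\|G^lz\|_{H^k}\le C_k(3r/2)^l\|z\|_{H^k}$.*
2. *There are $z_j\in C_Q^\infty$, $j\ge0$, with*
$$Gz_{j+1}=z_j,\qquad\|z_j\|_{H^k}\le C_kr^{-j}\ \text{ for all }k,\qquad\|z_j\|_{L^2}\gtrsim r^{-j}.$$

*Proof.* **Step 1: the equations in labels.** Let $\pi_t$ map the $00$-label of a point at time $t$ to its $11$-label. This affine map preserves the diagonal $\mathbb R(1,\dots,1)$. Its linear part is $-\lambda(t)\,\mathrm{Id}$, where
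$$\lambda(t)=\frac{\rho_0}{\rho_1}=\frac{L(t+1)}{\Lambda t+1}.$$
The function $\lambda$ is decreasing, and $\lambda(t_-)=\frac{L+0.8}{1.6L+1}\le\frac23$. The operator $C_t\psi=\lambda^{d/2}\psi\circ\pi_t$ satisfies
$$\|\nabla^kC_t\psi\|_{L^2}=\lambda^k\|\nabla^k\psi\|_{L^2}. \tag{4.1}$$

With $\psi_1=\tilde b_{11}$ and $\psi_0=\overline{\tilde b_{00}}$, system (3.4) becomes
$$\partial_t\psi_1=-iV\psi_1-ig\,C_t^{-1}\psi_0,\qquad\partial_t\psi_0=iV\psi_0+i\bar g\,C_t\psi_1. \tag{4.2}$$
In each equation, $V$ and $g$ are expressed in the corresponding label. They vanish on the signal tubes for $t\notin I$. Therefore
$$Gz=\omega\,\overline{\psi_0(t_+)},\qquad\text{where }(\psi_1,\psi_0)(t_-)=(z,0).$$
This formula extends $G$ to a bounded antilinear operator on every $H^k(\mathbb R^d)$. Since $g$ is supported in $\mathcal T_{01}\cap\mathcal T_{10}\subset\mathcal T_{00}$, the function $Gz$ is always supported in $Q$.

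**Step 2: positivity on the diagonal.** Let $\theta_1(t,x)=\int_{t_-}^tV$ along the $11$-ray through $(t,x)$. Let $\theta_0(t,x)=-\int_t^{t_+}V$ along the $00$-ray. Put
$$\psi_1^\sharp=e^{i\theta_1}\psi_1,\qquad\psi_0^\sharp=e^{-i\theta_0}\psi_0,\qquad\Gamma=-ig\,e^{i(\theta_0+\theta_1)}.$$
Then $\psi_1^\sharp(t_-)=z$, $\psi_0^\sharp(t_+)=\psi_0(t_+)$, and
$$\partial_t\psi_1^\sharp=\Gamma\,C_t^{-1}\psi_0^\sharp,\qquad\partial_t\psi_0^\sharp=\overline\Gamma\,C_t\psi_1^\sharp . \tag{4.3}$$

We have $\Gamma=|g|e^{i(\vartheta(y)+\Theta(t,x))}$, where $y$ is the $01$-label of $(t,x)$ and
$$\Theta=\arg(-i\kappa)+\theta_0+\theta_1-\Theta_{01}-\Theta_{10}.$$
The function $\Theta$ is smooth, real, and independent of $\vartheta$.

At a diagonal point $x=(\xi,\dots,\xi)$ we have $y_1=Y_0(t,\xi)$ and $y_2=Y_1(t,\xi)$. By (2.2) and (2.3), $(t,\xi)$ is a smooth function of $(y_1,y_2)$ near $[-\delta,\delta]^2$. We may therefore define
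$$\vartheta(y)=-\Theta\big(t(y_1,y_2),\ \xi(y_1,y_2)(1,\dots,1)\big).$$
With this choice, $\Gamma=|g|$ at all diagonal points.

System (4.3) restricts to the diagonal, where its coefficients are now nonnegative. Let $z\in C_Q^\infty$ be nonnegative on the diagonal. Picard iteration gives $\psi_0^\sharp\ge0$ and $\psi_1^\sharp\ge z$ there. Hence, for diagonal $y$,
$$Gz(y)\ge\omega\int_I|g|\,\lambda(t)^{d/2}z(\pi_ty)\,dt\ge0,$$
where $g$ is evaluated on the $00$-ray with label $y$.

Let $Z$ be the part of the diagonal in $\frac12Q$, and let $y\in Z$. By Lemma 2.1, $\pi_ty$ runs through all of $Z$ as $t$ runs through $I$. Its speed is bounded, so the time it spends in $Z$ is bounded below. At those times both pump labels lie in $\frac12Q$, and so $|g|\gtrsim A^{p-1}$. Thus
$$\min_ZGz\ge c_1A^{p-1}\min_Zz,$$
where $c_1>0$ depends only on $d,p,L,\delta$. Fix $A$ with $c_1A^{p-1}\ge2$. Iterating from $z=\chi$ gives
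$$\|G^l\chi\|_{L^\infty}\ge2^l\qquad(l\ge0). \tag{4.4}$$

**Step 3: high derivatives contract.** We use the norm $\|z\|_{H^k}=\|z\|_{L^2}+\|\nabla^kz\|_{L^2}$. Set
$$e_k(t)=\|\nabla^k\psi_0\|_{L^2}+\lambda(t)^k\|\nabla^k\psi_1\|_{L^2}.$$
Differentiate (4.2) $k$ times. Terms in which a derivative falls on $V$ or $g$ are bounded by $C_k\|z\|_{H^{k-1}}$. By (4.1) and $\lambda'\le0$, on $I$ we obtain
$$e_k'\le(\|V\|_{L^\infty}+\|g\|_{L^\infty})\,e_k+C_k\|z\|_{H^{k-1}}.$$
Since $e_k(t_-)\le(2/3)^k\|\nabla^kz\|_{L^2}$, it follows that
$$\|Gz\|_{H^k}\le C_0(2/3)^k\|z\|_{H^k}+C_k\|z\|_{H^{k-1}}, \tag{4.5}$$
with $C_0$ independent of $k$.

**Step 4: the spectrum.** Fix an integer $k_0>d/2$ with $C_0(2/3)^{k_0}\le\frac14$, and let $k\ge k_0$. Let $P$ be the Fourier projection onto a ball centered at the origin. If the ball is large enough, (4.5) shows that $G_1=G(1-P)$ has norm at most $\frac12$ on both $H^{k_0}$ and $H^k$. Write
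$$G^2=G_1^2+G_2,\qquad G_2=G_1GP+GPG.$$
The operators $G^2$, $G_1^2$ and $G_2$ are complex-linear. The last maps $L^2$ continuously into $C^\infty_Q$, so it is compact on $H^k$.

Let $|\zeta|>\frac14$. By the Fredholm alternative, $\zeta$ is in the spectrum of $G^2$ on $H^k$ exactly when it is an eigenvalue. An eigenfunction $e\in H^{k_0}$ satisfies
$$e=\sum_{l\ge0}\zeta^{-l-1}G_1^{2l}G_2e\in H^k.$$
Hence this part of the spectrum is the same for all $k\ge k_0$, and its eigenfunctions belong to $C_Q^\infty$.

Let $r^2$ be the spectral radius of $G^2$ on $H^{k_0}$. By (4.4) and Sobolev embedding, $r\ge2$. So $r^2$ is the spectral radius on every $H^k$, $k\ge k_0$. This proves assertion 1.

Choose $0\ne e\in C_Q^\infty$ with $G^2e=\zeta e$ and $|\zeta|=r^2$. Put $z_{2l}=\zeta^{-l}e$ and $z_{2l+1}=Gz_{2l+2}$. Since $Ge\ne0$, assertion 2 follows. ∎

From now on $A$ and $\vartheta$ are fixed. We write $r=2^{\beta_0}$, with $\beta_0\ge1$.

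## 5. The infinite chain

We consider sequences $(a^j)_{j\ge0}$ of amplitudes with a common finite set of indices $\mu$. A sequence is $O(h^\beta)$ in $\mathcal A$ if $h_j^{-\beta}a^j$ is bounded in every seminorm of $\mathcal A$. We use the same notation for $\mathcal A'$ and $C_Q^\infty$.

A *chain* is such a sequence in $\mathcal A$ with
$$\operatorname{In}a^j=\operatorname{Out}a^{j+1}\qquad(j\ge0).$$
A function *vanishes to order $l$* if its time derivatives of order less than $l$ vanish at $t=0$.

**Proposition 5.1.** *For every integer $N\ge1$ and every $c\in[0,1]$ there is a chain with the following properties. The bounds are uniform in $c$.*

1. *$a^j-a^*=O(h)$ in $\mathcal A$, and the pump components of $a^j$ and $a^*$ agree at $t=0$.*
2. *$\mathcal E_{h_j}(a^j)=O(h^N)$ in $\mathcal A'$, and its pump components vanish to order $N$.*
3. *$\operatorname{In}a^j=cz_j+O(h^{\beta_0+1})$.*

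*Proof.* **The correction step.** Suppose that a chain $(a^j)$ has property 1 and that
$$f^j:=\mathcal E_{h_j}(a^j)=O(h^\beta)\ \text{ in }\mathcal A',\qquad\beta\ge1 .$$
Suppose also that we have $z_j'=O(h^\beta)$ in $C_Q^\infty$ for which
$$b^j=\mathcal S(-\Pi f^j,z_j')$$
is a chain. By Lemma 3.1, $b^j=O(h^\beta)$. Dropping the index $j$, put
$$b^\perp=h\,\Omega^{-1}\Pi^\perp\big(f-\mathcal N'(a^*)b\big)=O(h^{\beta+1}).$$
Then $a+b+b^\perp$ is a chain with property 1. By construction,
$$f+iXb-h^{-1}\Omega b^\perp=\mathcal N'(a^*)b .$$
So (3.3) gives
$$\mathcal E_h(a+b+b^\perp)=iXb^\perp+\tfrac h2\Delta(b+b^\perp)-\big[\mathcal N(a+b+b^\perp)-\mathcal N(a)-\mathcal N'(a^*)b\big]. \tag{5.1}$$
This is $O(h^{\beta+1})$ in $\mathcal A'$, by (a)–(c), because $a-a^*=O(h)$ and $2\beta\ge\beta+1$.

The step also improves the order of vanishing. For $t<t_-$ we have $b^\perp=0$, and the components decouple. Each pump profile of $b$ solves a linear ordinary differential equation with zero initial value. If the pump components of $f$ vanish to order $l$, those of $b$ therefore vanish to order $l+1$. By (5.1), so do those of the new residual.

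**Start.** Take
$$a^j=a^*-h_j\Omega^{-1}\Pi^\perp\mathcal N(a^*).$$
By (3.3) its residual is $O(h)$. This amplitude and its residual contain only indices with $m+n=1$. In particular their signal components vanish, so $(a^j)$ is a chain.

**Orders below $\beta_0$.** While $\beta<\beta_0$, apply the step with $z_j'=0$. All indices continue to satisfy $m+n=1$, so the chain condition is trivial. After finitely many steps the residual is $O(h^{\beta_0})$.

**Order $\beta_0$.** Apply the step with $\beta=\beta_0$ and $z'_j=cz_j$. The signal components of $f^j$ vanish, so
$$\operatorname{Out}b^{j+1}=cGz_{j+1}=cz_j=\operatorname{In}b^j .$$
After this step, $\operatorname{In}a^j=cz_j$.

**Higher orders.** Now $\beta\ge\beta_0+1$. Put
$$o_j=\operatorname{Out}\mathcal S(-\Pi f^j,0)=O(h^\beta),\qquad z_j'=\sum_{l\ge0}G^lo_{j+1+l}.$$
Since $2^\beta\ge2r$, Proposition 4.1(1) shows that the series converges in $C_Q^\infty$ and that $z'_j=O(h^\beta)$. It satisfies $z_j'=Gz'_{j+1}+o_{j+1}$, which is the chain condition for $(b^j)$. Finitely many such steps give property 2, and they preserve property 3. ∎

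## 6. The approximate solutions

Let $0\le s<s_c$. Fix $\sigma$ and a non-integer $\sigma'$ with
$$\tfrac d2<\sigma<\sigma'<\tfrac d2+s_c .$$
Choose $L$ so large that
$$\omega(2L)^s<1,\qquad\Lambda^{\nu-d/2}(2L)^{\sigma'}<1. \tag{6.1}$$
This is possible because the exponents of $L$ are $s-s_c$ and $\sigma'-\frac d2-s_c$, both negative. Choose any $\delta\in(0,\frac1{10}]$, and then $a^*$ as in Proposition 4.1. Put
$$C_*=1+\sup_{t,x}\,(1+t)^{d/2}\big(|a_{01}^*|+|a_{10}^*|\big).$$
This constant is fixed before the order of approximation $M$ is chosen.

Let $t_j=\Lambda^{-j-1}$, and let $Q_j$ be the section of $\mathcal T_{j+1,j+1}$ at time $t_j$.

**Proposition 6.1.** *Let $M\ge1$ be an integer. For all large $J$ there are functions $U^c\in C([0,\infty);H^s)\cap C((0,\infty);C^{\sigma'})$, $c\in[0,1]$, which vanish outside $\bigcup_{j\ge J}\mathcal D_j$ and satisfy*
$$i\partial_tU^c+\tfrac12\Delta U^c=F(U^c)+R^c$$
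*in Duhamel form. The datum $U^c(0)$ is independent of $c$, compactly supported, and smooth away from $0$. There are $\varepsilon_J\to0$, independent of $c$, such that*
$$\|U^c\|_{L^\infty_tH^s}+\|F(U^c)\|_{L^1_tH^s}\le\varepsilon_J, \tag{6.2}$$
$$\|U^c(t)\|_{L^\infty}\le C_*t^{-\nu},\qquad\|U^c(t)\|_{C^{\sigma'}}\le\varepsilon_Jt^{-d/2}, \tag{6.3}$$
$$\|R^c(t)\|_{H^\sigma}\le\varepsilon_J\min(t^M,t^{-2}). \tag{6.4}$$
*Moreover,*
$$\lim_{j\to\infty}\frac{\|U^c(t_j)\|_{L^2(Q_j)}}{\omega^j\|z_j\|_{L^2}}=c. \tag{6.5}$$

*Proof.* Choose $N\ge M$ with
$$\Lambda^{M+1}\omega(2L)^\sigma2^{-N}<1, \tag{6.6}$$
and take the chain of Proposition 5.1. Let
$$v_j=\sum_\mu a^j_\mu e^{i\Psi_\mu/h_j},\qquad R_j=\sum_\mu\mathcal E_{h_j}(a^j)_\mu e^{i\Psi_\mu/h_j}.$$
In both sums, delete the term $\mu=11$ for $t<\Lambda^{-1}$. If $j>J$, also delete the term $\mu=00$ for $t\ge1$. At those times the components decouple. Thus $v_j$ solves (3.1) with error $R_j$ for $t\ne\Lambda^{-1},1$. Put
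$$U_j=\Lambda^{j\nu}v_j\circ S_j,\qquad U^c=\sum_{j\ge J}U_j,\qquad R^c=\sum_{j\ge J}\Lambda^{j(\nu+1)}R_j\circ S_j .$$
The function $U_j$ vanishes outside $\mathcal D_j$. By Lemma 2.2, $F(U^c)=\sum_jF(U_j)$.

**Estimates.** The spatial derivatives of $\Psi_\mu$ of positive order are bounded on $K_\mu$. Hence, for each integer $k\ge0$,
$$\|v_j(t)\|_{H^k}+(1+t)^{d/2}\|v_j(t)\|_{C^k}\lesssim h_j^{-k},\qquad\|R_j(t)\|_{H^k}\lesssim h_j^{N-k}\min(t^M,t^{-2}).$$
For the factor $t^M$, note that only the pump components remain when $t<\Lambda^{-1}$, and apply Taylor's formula with Proposition 5.1(2). Scaling and interpolation give
$$\|U_j(t)\|_{H^s}\lesssim(\omega(2L)^s)^j,\qquad\|U_j(t)\|_{C^{\sigma'}}\lesssim\Lambda^{j\nu}(2L)^{j\sigma'}(\Lambda^jt)^{-d/2}.$$

Since $a^j-a^*=O(h)$, for large $J$ and all $j\ge J$ we also have
$$\|U_j(t)\|_{L^\infty}\le C_*\Lambda^{j\nu}(1+\Lambda^jt)^{-d/2}\le C_*t^{-\nu}.$$
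In particular, $\int_0^\infty\|U_j\|_{L^\infty}^{p-1}dt\lesssim1$. The inequality $\|F(U_j)\|_{H^s}\lesssim\|U_j\|^{p-1}_{L^\infty}\|U_j\|_{H^s}$ then gives
$$\|F(U_j)\|_{L^1_tH^s}\lesssim(\omega(2L)^s)^j.$$

Now (6.2) and (6.3) follow from (6.1) and the disjointness of the $\mathcal D_j$. Estimate (6.4) follows from (6.6) and
$$\|R^c(t)\|_{H^\sigma}\lesssim\sum_{j\ge J}\big(\Lambda\omega(2L)^\sigma2^{-N}\big)^j\min\big((\Lambda^jt)^M,(\Lambda^jt)^{-2}\big).$$

**The equation.** At time $t_j$, the function $U_j$ gains its $11$-term and $U_{j+1}$ loses its $00$-term. With $y_i=Y_{j+1}(t_j,x_i)$ and $\Phi=\sum_i\varphi_{j+1}(t_j,x_i)$, these terms are
$$\Lambda^{j\nu}(L/2)^{d/2}(\operatorname{In}a^j)(y)\,e^{i\Phi}\qquad\text{and}\qquad\Lambda^{(j+1)\nu}2^{-d/2}\omega^{-1}(\operatorname{Out}a^{j+1})(y)\,e^{i\Phi}.$$
They are equal, by the chain condition and the definition of $\omega$.

So the partial sum $\sum_{j=J}^{J'}U_j$ has at most one jump, at time $t_{J'}$. The $H^s$ norm of this jump tends to zero as $J'\to\infty$. By the estimates above, we may pass to the limit in Duhamel's formula for the partial sums. This gives the equation and continuity in $H^s$. The series converges in $C^{\sigma'}$ uniformly for $t$ bounded away from zero, which gives continuity in that space.

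**Datum and signal.** At $t=0$ only the pump components are present, and they equal those of $a^*$. So $U_j(0)$ is smooth, independent of $c$, and supported where $|x|\sim L^{-j}$.

On $Q_j$, the function $U^c(t_j)$ consists of the $11$-term of $U_j$ alone. Its $L^2$ norm is $\omega^j\|\operatorname{In}a^j\|_{L^2}$. Propositions 5.1(3) and 4.1(2) give (6.5). ∎

## 7. Removing the error

We use the product estimate
$$\|fw\|_{H^\sigma}\lesssim\|f\|_{L^\infty}\|w\|_{H^\sigma}+\|f\|_{C^{\sigma'}}\|w\|_{L^2}. \tag{7.1}$$
It follows from the Littlewood–Paley decomposition. The paraproduct in which $f$ has much lower frequency than $w$ is bounded by the first term. The rest is bounded by $\sum_k2^{k\sigma}\|f_k\|_{L^\infty}\|w\|_{L^2}$, where $f_k$ are the dyadic pieces of $f$. This sum converges because $\sigma'>\sigma$.

Put $D=d(p-1)/2$.

**Lemma 7.1.** *There is $M_0=M_0(C_*,d,p,\sigma,\sigma')$ with the following property. Let $M\ge M_0$ and $T,\eta\in(0,1]$. Suppose that $U\in C((0,T];C^{\sigma'})$ and $R\in L^1((0,T);H^\sigma)$ satisfy*
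$$\|U(t)\|_{L^\infty}\le C_*t^{-\nu},\qquad\|U(t)\|_{C^{\sigma'}}\le t^{-d/2},\qquad\|R(t)\|_{H^\sigma}\le\eta t^M.$$
*Then there is $w\in C([0,T];H^\sigma)$ with $F(U+w)-F(U)\in L^1_tH^\sigma$ and*
$$w(t)=-i\int_0^te^{i(t-t')\Delta/2}\big[F(U+w)-F(U)-R\big](t')\,dt'. \tag{7.2}$$
*It satisfies $\|w(t)\|_{L^2}\le\eta t^M$ and $\|w(t)\|_{H^\sigma}\le\eta t^{M-D}$.*

*Proof.* Let $M\ge3D$. We work in the unit ball of the norm
$$\|w\|_*=\sup_{0<t\le T}\big(t^{-M}\|w(t)\|_{L^2}+t^{D-M}\|w(t)\|_{H^\sigma}\big).$$
Constants in this proof are independent of $M$.

Expand $F(U+w)-F(U)$ in $w$ and $\bar w$. The coefficients of the linear terms are $O(t^{-1})$ in $L^\infty$ and $O(t^{-D})$ in $C^{\sigma'}$. So these terms are bounded by $Ct^{M-1}\|w\|_*$ in $L^2$. By (7.1), they are bounded by $Ct^{M-D-1}\|w\|_*$ in $H^\sigma$.

Since $H^\sigma$ is an algebra, the other terms are bounded in $H^\sigma$ by
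$$Ct^{-D}t^{2(M-D)}\|w\|_*^2\le Ct^M\|w\|_*^2 .$$
The same multilinear estimates apply to differences. For $w,w'$ in the unit ball, they give
$$t^{1-M}\|F(U+w)-F(U+w')\|_{L^2}+t^{1+D-M}\|F(U+w)-F(U+w')\|_{H^\sigma}\le C\|w-w'\|_* .$$

Integrating in time, the right side of (7.2) has Lipschitz constant at most $2C/(M-D)$. At $w=0$ its norm is at most $2\eta/(M+1)$. For large $M$ these numbers are at most $\frac12$ and $\frac\eta2$. The contraction principle gives a fixed point with $\|w\|_*\le\eta$. ∎

## 8. Proofs of the main results

### Proof of Theorem A

Fix an integer $M\ge M_0$ with
$$\Lambda^{-M}<\omega/r. \tag{8.1}$$
Take $U^c,R^c$ from Proposition 6.1, with $J$ large and independent of $c$. Lemma 7.1, with $\eta=\varepsilon_J$, gives a correction $w^c$ on $[0,1]$.

We continue $w^c$ to $[1,\infty)$, using the norm
$$\|w\|_{\mathcal X}=\|w\|_{L^\infty_tH^\sigma}+\|w\|_{L^{p-1}_tL^\infty_x}.$$
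The pair $(p-1,d/s_c)$ is Schrödinger admissible: $p-1\ge2$, $2<d/s_c<\infty$, and $\frac2{p-1}+s_c=\frac d2$. The Strichartz estimate [KT] and Sobolev embedding therefore give
$$\|w\|_{\mathcal X}\lesssim\|w(1)\|_{H^\sigma}+\|(i\partial_t+\tfrac12\Delta)w\|_{L^1_tH^\sigma}.$$
By (6.3), $\|U^c\|_{L^{p-1}([1,\infty);C^{\sigma'})}\lesssim\varepsilon_J$. Then (7.1) and the fractional Leibniz rule give
$$\|F(U^c+w)-F(U^c+w')\|_{L^1_tH^\sigma}\lesssim(\varepsilon_J+\|w\|_{\mathcal X}+\|w'\|_{\mathcal X})^{p-1}\|w-w'\|_{\mathcal X}.$$
Also $\|w^c(1)\|_{H^\sigma}+\|R^c\|_{L^1_tH^\sigma}\lesssim\varepsilon_J$. For large $J$, the contraction principle extends $w^c$ to a solution of (7.2) on $[0,\infty)$, with $\|w^c\|_{\mathcal X}\lesssim\varepsilon_J$.

Set $u^c=U^c+w^c$. Since $\sigma>s$, this is a strong $H^s$ solution on $[0,\infty)$. Its datum $u_0=U^c(0)$ is independent of $c$. The two bounds in the theorem follow, for large $J$, from (6.2), (6.3) and $H^\sigma\subset L^\infty$.

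By (8.1) and Proposition 4.1(2),
$$\|w^c(t_j)\|_{L^2}\le t_j^M=o\big(\omega^j\|z_j\|_{L^2}\big).$$
So (6.5) yields
$$\lim_{j\to\infty}\frac{\|u^c(t_j)\|_{L^2(Q_j)}}{\omega^j\|z_j\|_{L^2}}=c. \tag{8.2}$$
The family therefore branches from $u_0$.

Finally, $e^{-it\Delta/2}u^c$ is absolutely continuous in $L^2$, and
$$\frac d{dt}\|u^c\|_{L^2}^2=2\operatorname{Re}\langle u^c,-iF(u^c)\rangle=0 .$$
Thus mass is conserved. ∎

### Proof of Theorem B

Let $s_E=\frac d2-\frac d{p+1}$. Each of the inequalities $s_c>1$, $s_E>1$ and $s_E<s_c$ is equivalent to $d(p-1)>2(p+1)$. So the range of $s$ is nonempty, and $H^s\subset H^1\cap L^{p+1}$. In particular, for $u=u^c$, the energy is continuous on $[0,\infty)$.

On a compact subinterval of $(0,\infty)$, the function $u$ is bounded in $H^1\cap L^\infty$. Thus $F(u)$ is bounded in $H^1$ and $\partial_tu$ is bounded in $H^{-1}$. Duhamel's formula gives
$$\frac d{dt}\,\frac12\|\nabla u\|_{L^2}^2=\operatorname{Re}\langle\nabla F(u),i\nabla u\rangle .$$

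Let $u_\epsilon$ be a spatial mollification of $u$. Its potential energy has derivative $2\operatorname{Re}\langle F(u_\epsilon),\partial_tu_\epsilon\rangle$. For almost every $t$, we have $F(u_\epsilon)\rightharpoonup F(u)$ in $H^1$ and $\partial_tu_\epsilon\to\partial_tu$ in $H^{-1}$, with uniform bounds. By dominated convergence,
$$\frac d{dt}\,\frac{2\kappa}{p+1}\int|u|^{p+1}=2\operatorname{Re}\big\langle F(u),\tfrac i2\Delta u-iF(u)\big\rangle=-\operatorname{Re}\langle\nabla F(u),i\nabla u\rangle .$$
So the energy is constant on $(0,\infty)$, and by continuity on $[0,\infty)$. ∎

### Proof of Theorem C

Fix any $s\in[0,s_c)$, and fix $L$ as in (6.1). Let $\Sigma$ be the union of the three lines spanned by
$$(1,\dots,1),\qquad(1,-2L,\dots,-2L),\qquad(-2L,1,\dots,1).$$
By (2.2), every $(t,x)\in\bigcup_{j\ge J}\mathcal D_j$ satisfies
$$\operatorname{dist}(x,\Sigma)\le C_d\,(\delta|x|+L^{-J}).$$
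Let $f\in C_c^\infty(\mathbb R^d\setminus\Sigma)$. Choose $\delta$ so small that, for all large $J$, the sets $\mathcal D_j$ do not meet $[0,\infty)\times\operatorname{supp}f$. Then choose $a^*$, $M$ and $U^c$ as above.

Let $v=\sum_{l=0}^{M+1}t^lf_l$, with $f_0=f$, be the Taylor polynomial determined recursively by (1.1). Each $f_l$ is smooth and supported in $\operatorname{supp}f$. The function $v$ solves (1.1) up to an error $O(t^{M+1})$ in $H^\sigma$.

By disjointness, $F(U^c+v)=F(U^c)+F(v)$. Hence $U^c+v$ and its error satisfy the hypotheses of Lemma 7.1 on a short interval independent of $c$. We obtain local strong $H^s$ solutions with datum $f+u_0$, and they satisfy (8.2). Here $\|u_0\|_{H^s}\le\varepsilon_J$ is arbitrarily small. The proofs of the conservation laws are unchanged. For the assertion about the energy space, we take $s\in[s_E,s_c)$.

It remains to check that such functions $f$ are dense. Let $\phi\in C_c^\infty(\mathbb R^{d-1})$ equal one near the origin, and put
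$$\phi_n=\frac1n\sum_{l=n+1}^{2n}\phi(2^l\,\cdot).$$
The $\dot H^{(d-1)/2}$ inner products of the summands are bounded and decay exponentially in the difference of their indices. Therefore $\phi_n\to0$ in $H^{(d-1)/2}\cap L^{p+1}(\mathbb R^{d-1})$, while $\phi_n=1$ near the origin.

Multiply a test function by $1-\phi_n$ in the variables orthogonal to each of the three lines in turn. This shows that $C_c^\infty(\mathbb R^d\setminus\Sigma)$ is dense in $H^s$ for $s\le\frac{d-1}2$. If $s_c>1$, then $d\ge3$, and it is also dense in $H^1\cap L^{p+1}$. ∎

### Proof of Corollary D

Apply Theorem A with $p=3$, $s=\alpha$ and $\kappa=\operatorname{sgn}b_0$. After a dilation and multiplication by a constant, the $u^c$ solve $i\partial_tu+\Delta u=b_0|u|^2u$. Since $s_c\neq0$, the scaling symmetry lets us normalize their common mass to one.

Put $\gamma_c^{(k)}=|u^c\rangle\langle u^c|^{\otimes k}$. The function $e^{-it\Delta}u^c$ is absolutely continuous in $L^2$, so the product rule gives the Duhamel form of the hierarchy. Moreover,
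$$\operatorname{Tr}|S^{(k,\alpha)}\gamma_c^{(k)}|=\|u^c\|_{H^\alpha}^{2k},\qquad\|S^{(k,\alpha)}B_{j,k+1}\gamma_c^{(k+1)}\|_{L^2}\le2\big\||u^c|^2u^c\big\|_{H^\alpha}\|u^c\|_{H^\alpha}^{2k-1}.$$
The stated bounds follow from $u^c\in L_t^\infty H^\alpha$ and $|u^c|^2u^c\in L^1_tH^\alpha$. The initial data coincide. By (8.2), the one-particle densities $|u^c|^2$ are pairwise distinct. ∎
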